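\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\def\N{{\mathbb N}}\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\T{{\mathbb T}}
\def\eps{\varepsilon}
\def\cA{{\mathcal A}}\def\cC{{\mathcal C}}\def\cK{{\mathcal K}}\def\cN{{\mathcal N}}\def\cX{{\mathcal X}}
\def\out{{\rm out}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Cantor spectrum for some planar quasi-periodic crystals}
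\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Bethe--Sommerfeld conjecture fails for quasi-periodic Schr\"odinger operators in the plane. We construct arbitrarily small potentials with six basic frequencies for which the spectrum of
\[
H=-\Delta+F_1(\theta_1+\omega_1x_1)+F_2(\theta_2+\omega_2x_2),\qquad F_j\in C^\infty(\T^3;\R),\quad \omega_j\in\R^3,
\]
is nowhere dense. The Fourier coefficients of $F_j$ can decay at any prescribed subexponential rate. The proof starts from the effective Hamiltonians that local Bloch data attach to a slowly modulated crystal. We prescribe these Hamiltonians on disjoint discs of the energy plane and glue them into a potential for which they are exact. This yields exponentially flat bands in prescribed energy windows, by a step that can be repeated indefinitely.
\end{abstract}

\section{Introduction}

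A periodic crystal in dimension $d\ge2$ has no spectral gaps at high energy. This is the Bethe--Sommerfeld conjecture, proved for smooth potentials in all dimensions by Parnovski \cite{Par}. The physical reason is that a weak potential Bragg-reflects only a small part of a large Fermi surface. This reason does not involve a lattice, so one expects the same conclusion for incommensurate structures.

In this paper, we study the operators on $L^2(\R^2)$ given by
\begin{equation}\label{eq:H}
H:=-\Delta+F_1(\theta_1+\omega_1x_1)+F_2(\theta_2+\omega_2x_2),\qquad \theta_1,\theta_2\in\T^3:=(\R/2\pi\Z)^3 .
\end{equation}
Here,
\begin{itemize}
\item each $\omega_j\in\R^3$ has rationally independent components, so the potential is quasi-periodic with six rationally independent frequency vectors;
\item each $F_j$ lies in the Banach space $\mathcal B$ of real functions on $\T^3$ with
\[
\|F\|_{\mathcal B}:=\sum_{k\in\Z^3}|\widehat F(k)|\,e^{\varphi(|k|)}<\infty,\qquad |k|:=|k_1|+|k_2|+|k_3| .
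\]
The weight $\varphi:\N\to[0,\infty)$ is fixed throughout, and we only assume that $\varphi(t)/t\to0$ as $t\to\infty$.
\end{itemize}
For $\varphi(t)=t/\log(2+t)$, for instance, $\mathcal B$ is quasi-analytic and is contained in every Gevrey class of order greater than one.

Karpeshina, Parnovski and Shterenberg \cite{KPS} proved the quasi-periodic Bethe--Sommerfeld conjecture for trigonometric polynomials and almost every choice of frequencies. Our question is whether regularity alone is enough: does the spectrum contain a half-line for \emph{every} smooth quasi-periodic potential in dimension $d\ge2$?

\subsection{The main result}

The answer is negative. The spectrum need not contain any interval.

\begin{theorem}\label{th:intro}
For every $\beta>0$ there are $F_1,F_2\in\mathcal B$ with $\|F_j\|_{\mathcal B}<\beta$, and rationally independent $\omega_1,\omega_2\in\R^3$, such that $\sigma(H)$ is nowhere dense and has no isolated points for all $\theta_1,\theta_2$. In particular, $H$ has spectral gaps at arbitrarily high energies. The pair $(\omega_1,\omega_2)$ can be taken in any nonempty open subset of $\R^3\times\R^3$.
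\end{theorem}

\subsection{Effective Hamiltonians and almost flat bands}

Our starting point is the paper of Meng \cite{Meng} on two-scale Hamiltonians. There the slow variable is frozen, and the Bloch data near one energy determine an effective Hamiltonian. It is of Schr\"odinger type at a band edge and of Dirac type at a crossing of two bands. Its localized states give approximate eigenfunctions of the full operator, and almost flat bands of its supercell approximations.

To open gaps one must control the whole spectrum, for all phases, in a form that can be iterated. We achieve this by using Meng's correspondence in the opposite direction. Given a one-dimensional finite-gap potential, we choose a disc of radius about $\delta$ around each band edge and around finitely many energies inside the bands. On the first kind of disc we prescribe the effective system of the band edge. On the second kind we prescribe the Dirac system
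\begin{equation}\label{eq:Dirac}
y'=\big(i\,a(\zeta-\delta\cos\eps x)\,\sigma_3+\gamma\sigma_1\big)y,\qquad \eps\ll\gamma\ll\delta .
\end{equation}
Here $\zeta$ is the energy, $a$ is the local Bloch momentum and $\sigma_j$ are the Pauli matrices. We then reconstruct a nearby quasi-periodic potential whose eigenvalue equation is exactly conjugate to these systems. It is again finite-gap. In a window of length almost $2\delta$ around each chosen energy, it has $O(1/\eps)$ bands of length $O(e^{-c\gamma^2/\eps})$. This is Theorem \ref{th:flat}.

The windows cannot overlap, so some intervals of spectrum survive. The spectrum of \eqref{eq:H} is the sum of two one-dimensional spectra, and we build these against each other. The surviving intervals of the second spectrum are matched with gaps opened beforehand in the first. The $n$ flat bands of the second spectrum have length $e^{-cn}$. They are then matched with new gaps of the first, which we can make of length $e^{-o(n)}$.

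\subsection{Related literature}

Before \cite{KPS}, a half-line of spectrum was found in \cite{KS} for planar trigonometric polynomials with a Diophantine frequency. It is remarked in \cite{KPS} that the result there may extend to exponentially decaying Fourier coefficients. Theorem \ref{th:intro} shows that, for any slower rate of decay, some frequencies must be excluded.

The closest negative result is due to Damanik, Fillman and Gorodetski \cite{DFG19}. They obtain Cantor spectrum in every dimension for separable \emph{limit-periodic} potentials, building on \cite{A09,DFL}. We borrow the separable form from them. Their construction adds new frequencies at every stage, whereas ours must stay on one torus. The problem of finding thin quasi-periodic spectra in the continuum is raised in \cite{DFL}. For discrete operators, which have no high-energy regime, multidimensional quasi-periodic Cantor spectrum was obtained by Helffer, Liu, Qu and Zhou \cite{HLQZ}. The continuum Fibonacci models of \cite{DFG21} have a Cantor part together with a half-line. The corresponding question for periodic Maxwell media is studied in \cite{AGQ}.

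Several of our tools are classical. Exponentially thin bands under slow modulation appear in \cite{HS,FK}. Repeated slow deformation is the method of Avila \cite{A15}, and the passage through resonant frequencies is in the spirit of \cite{AK}. Our gluing lemma combines conformal welding with the dressing method \cite{ZS} and a small-norm Riemann--Hilbert argument as in \cite{DZ}. We also use Neishtadt's averaging scheme \cite{Nei}.

\medskip
{\bf Organization of the paper.} Section \ref{sec:2} recalls finite-gap theory. Section \ref{sec:3} describes the local Bloch data and states the main results. Section \ref{sec:4} studies the system \eqref{eq:Dirac}. In Section \ref{sec:5} we deduce Theorem \ref{th:intro} from Theorem \ref{th:flat}, which is proved in Section \ref{sec:6}.

\section{Finite-gap potentials and notation}\label{sec:2}

\subsection{Finite-gap potentials}\label{sec:fg}

For a pair $P=(F,\omega)\in\mathcal B\times\R^3$, set
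\[
H_{P,\theta}:=-\frac{d^2}{dx^2}+F(\theta+\omega x),\qquad \Sigma(P):=\overline{\bigcup_{\theta\in\T^3}\sigma(H_{P,\theta})} .
\]
If $\omega$ is rationally independent, then $\sigma(H_{P,\theta})=\Sigma(P)$ for all $\theta$, and this set has no isolated points \cite{PF}.

A \emph{finite-gap set} is a set $S=[e_0,e_1]\cup\dots\cup[e_{2g},\infty)$ with $g\ge0$ and $e_0<\dots<e_{2g}$. The points of $\partial S$ are its \emph{edges}. We call $P$ \emph{admissible} if $\omega$ is rationally independent, $\Sigma(P)$ is a finite-gap set, and the Lyapunov exponent vanishes on $\Sigma(P)$. For example, $(0,\omega)$ is admissible for every rationally independent $\omega$.

We use the following known facts; see \cite{IM,BBEIM,Craig}.

\medskip
\noindent{\bf The Its--Matveev formulas.} Consider the curve $\mathsf y^2=\prod_j(w-e_j)$, with $a$-cycles around the bounded gaps. Let $\mathbf a$ be its Abel map based at infinity. Let $\Theta$ be its theta function, scaled to be $2\pi$-periodic; it is positive on $\R^g$.

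The quasi-momentum $p$ satisfies $dp=\Pi(w)\,dw/(2\mathsf y)$, where $\Pi$ is monic of degree $g$ with one zero inside each bounded gap. It is real exactly over $S$. Near infinity it is odd in $\sqrt w$ and equals $\sqrt w+O(1/\sqrt w)$. Let $\nu_j$ be $2\pi$ times the integrated density of states in the $j$-th bounded gap. At every edge, $2p\in\Z^g\cdot\nu$.

The reflectionless potentials with spectrum $S$ are the functions $U_S(\alpha+\nu x)$, $\alpha\in\T^g$, where $U_S={\rm const}-2(\nu\cdot\nabla)^2\log\Theta$. For a point $\mathfrak p$ of the curve over $w$, the eigenvalue equation at energy $w$ has the solution
\begin{equation}\label{eq:BA}
e^{ip(\mathfrak p)x}\chi(\alpha+\nu x,\mathfrak p),\qquad \chi(\alpha,\mathfrak p):=\Theta(\alpha+\mathbf a(\mathfrak p))/\Theta(\alpha).
\end{equation}
The Wronskian of the solutions attached to the two points over $w$ is, locally, $\mathsf y$ times a holomorphic function without zeros.

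All these objects depend real-analytically on the edges, and the map $(e_0,\dots,e_{2g})\mapsto\nu$ is a submersion. Indeed, by Rauch's formula, $\partial\nu/\partial e_j$ is a nonzero multiple of the derivative of $\mathbf a$ at the branch point $e_j$. Any $g$ of these vectors are independent, by a Vandermonde determinant.

\medskip
\noindent{\bf Admissible pairs.} Let $P$ be admissible and $S=\Sigma(P)$. By Kotani's theorem \cite{Kot}, $F(\theta+\omega x)$ is reflectionless for almost every $\theta$. By gap labelling \cite{JM}, $\nu=\mathbf K\omega$ for an integer $g\times3$ matrix $\mathbf K$. Since the orbits are dense in $\T^3$,
\begin{equation}\label{eq:rep}
F(\theta)=U_S(\alpha+\mathbf K\theta)\qquad\text{for some }\alpha\in\T^g .
\end{equation}
By the submersion property, for $\omega'$ near $\omega$ there is a finite-gap set $S_{\omega'}$, analytic in $\omega'$, with $S_\omega=S$ and $\nu(S_{\omega'})=\mathbf K\omega'$. Set
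\begin{equation}\label{eq:family}
P_{\omega'}:=\big(U_{S_{\omega'}}(\alpha+\mathbf K\,\cdot\,),\ \omega'\big).
\end{equation}
These functions are holomorphic in a common strip, so $P_{\omega'}$ is continuous in $\omega'$ with values in $\mathcal B\times\R^3$. If $\omega'$ is rationally independent, then $P_{\omega'}$ is admissible with spectrum $S_{\omega'}$.

\subsection{Notation}

\noindent{\bf Systems.} We write $D:=\omega\cdot\nabla_\theta$ and
\[
L_F(\theta,w):=\begin{pmatrix}0&1\\F(\theta)-w&0\end{pmatrix}.
\]
A matrix function $L(\theta)$ defines the systems $y'=L(\theta+\omega x)y$. We write
\[
B:L_1\to L_2\qquad\text{if $B(\theta)$ is invertible and }DB=L_2B-BL_1 .
\]
Then $B$ maps solutions of the first system to solutions of the second. We allow $B$ to be $2\pi$-periodic only up to sign.

\medskip
\noindent{\bf Norms and symmetry.} We denote by $|\cdot|_h$ the supremum over the strip $\max_j|\im\theta_j|<h$. Since $\varphi(t)=o(t)$, for every $h>0$ there is $C_h$ such that
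\begin{equation}\label{eq:embed}
\|F\|_{\mathcal B}\le C_h|F|_h .
\end{equation}
We set $f^\sharp(\theta,w):=\overline{f(\bar\theta,\bar w)}$, entrywise for matrices, and call $f$ \emph{real} if $f^\sharp=f$. The mean over $X\in\T$ is denoted by $\langle\cdot\rangle$.

\section{Local Bloch data and main results}\label{sec:3}

\subsection{Bloch frames}

Let $P$ be admissible with spectrum $S$. A \emph{frame} is a holomorphic matrix function $\Phi(\theta,w)$ with
\[
\Phi:\ iq(w)\sigma_3\to L_F(\cdot,w),
\]
where the \emph{exponent} $q$ is holomorphic and non-constant. The frame is \emph{normalized} if the diagonal of $\Phi^{-1}\partial_w\Phi$ vanishes at $\theta=0$.

\begin{lemma}\label{lem:frames}
\begin{enumerate}
\item[(i)] On every disc without edges and for every $k\in\Z^3$, there is a normalized frame with exponent $p-k\cdot\omega/2$. For discs in a fixed bounded set, it can be chosen so that
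\begin{equation}\label{eq:framebound}
|\Phi^{\pm1}(\cdot,w)|_h\le Ce^{h|k|}\dist(w,\partial S)^{-1},\qquad 0<h\le h_0 .
\end{equation}
The constants $C$ and $h_0$ are locally uniform in the family \eqref{eq:family}.
\item[(ii)] The matrix $W:=\partial_w\Phi\,\Phi^{-1}$ is the same for all normalized frames. It is real, holomorphic on $\C\setminus\partial S$, and $O(1/w)$ at infinity.
\item[(iii)] Near each edge $e$ there are real matrices $B_e(\theta,w)$ and $C_e(w)$, holomorphic also at $w=e$, with $B_e:C_e\to L_F$ and ${\rm tr}\,C_e=0$. Frames whose exponent vanishes at $e$ exist, and they satisfy $\Phi(\theta,w)=B_e(\theta,w)\Phi(0,w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Evaluate $\chi$ at $\alpha+\mathbf K\theta$ and set $v:=e^{ik\cdot\theta/2}(\chi,D\chi+ip\chi)^T$. By \eqref{eq:BA},
\[
Dv=L_Fv-i(p-k\cdot\omega/2)v .
\]
This vector, together with the one obtained from the other sheet and from $-k$, forms a frame. Its determinant is independent of $\theta$. We normalize it by a diagonal right factor $d(w)$ with $d^{-1}d'=-\diag(\Phi^{-1}\partial_w\Phi)|_{\theta=0}$.

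Let $\Phi,\widetilde\Phi$ be two frames. Each entry $u$ of $\Phi^{-1}\widetilde\Phi$ solves $Du=i(\pm q\pm\tilde q)u$. If $u\not\equiv0$, then $u$ is a single Fourier mode and $\pm q\pm\tilde q$ is constant. Since $q$ is not constant, after a possible exchange of columns we have
\begin{equation}\label{eq:unique}
\widetilde\Phi=\Phi\,e^{ik\cdot\theta\sigma_3/2}d(w),\qquad \tilde q=q-k\cdot\omega/2,
\end{equation}
with $k\in\Z^3$ and $d$ diagonal. If both frames are normalized, $d$ is constant. Hence $W$ is well defined. It is real because $\Phi^\sharp$ is also a normalized frame.

Near an edge, put $w=e+t^2$ and choose $k$ with $k\cdot\omega=2p(e)$. Then $q$ is odd in $t$, with a simple zero. The frame $(v(t),v(-t))$ equals $B_0\left(\begin{smallmatrix}1&1\\t&-t\end{smallmatrix}\right)$, where
\[
B_0:=\Big(\frac{v(t)+v(-t)}2,\ \frac{v(t)-v(-t)}{2t}\Big):\ \begin{pmatrix}0&iq/t\\ iqt&0\end{pmatrix}\to L_F .
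\]
Both matrices in this formula are holomorphic in $w$, and $B_0$ is invertible because the Wronskian has a simple zero in $t$. Set $B_e:=B_0(\theta,w)B_0(0,w)^{-1}$, and conjugate the constant matrix accordingly to get $C_e$. By \eqref{eq:unique}, $B_e=\Phi(\theta,w)\Phi(0,w)^{-1}$ for every frame whose exponent vanishes at $e$. Applying this to $\Phi^\sharp$ shows that $B_e$, and hence $C_e$, is real.

For the frame $(v(t),v(-t))$, the diagonal entries of $\Phi^{-1}\partial_t\Phi$ are $1/(2t)+O(1)$. So the normalizing factor is $t^{-1/2}e^{O(1)}$. This proves \eqref{eq:framebound} near the edges, and compactness proves it elsewhere.

Near infinity, put $t=w^{-1/2}$ and $k=0$. Then $(v(t),v(-t))$ is $\diag(1,i/t)$ times a matrix that is holomorphic and invertible at $t=0$. Hence $\Phi^{-1}\partial_w\Phi=O(t^2)$ and $W=O(t)$. As $W$ is single-valued, $W=O(1/w)$.
\end{proof}

\subsection{Main results}

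We flatten the bands in windows of the following kind.

\begin{assumption}[Separated windows]\label{ass}
Let $S$ be a finite-gap set, $\Lambda\in\R$, $\delta>0$ and $0<\rho\le1/10$. We assume that $\Xi$ is a finite subset of $(S\setminus\partial S)\cap(-\infty,\Lambda]$, and that distinct points of $\Xi\cup\partial S$ are at distance at least $2(1+5\rho)\delta$. The \emph{window} of $\xi\in\Xi$ is
\[
I_\xi:=[\xi-(1-\rho)\delta,\ \xi+(1-\rho)\delta].
\]
\end{assumption}

\begin{theorem}[Almost flat bands]\label{th:flat}
Let $P$ be admissible, $\Lambda\in\R$ and $\beta>0$. There are a finite-gap set $S$ and $\delta_0\in(0,1)$ such that, for all $\rho\in(0,1/10]$ and $s>0$, there is $C\ge1$ with the following property. Suppose that
\begin{equation}\label{eq:range}
0<\delta\le\delta_0,\qquad 0<\gamma\le C^{-1}e^{-s/\delta},\qquad 0<\eps\le\gamma^3,
\end{equation}
and that $\Xi$ satisfies Assumption \ref{ass}. Then there is an admissible pair $P'$ with $\|P'-P\|<\beta$ such that:
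\begin{enumerate}
\item[(a)] $\Sigma(P')\subset S+[-2\delta,2\delta]$;
\item[(b)] for each $\xi\in\Xi$, the set $\Sigma(P')\cap I_\xi$ is a union of at most $C/\eps$ intervals, each of length at most $C\exp(-\gamma^2/(C\eps))$;
\item[(c)] any interval of length $\eps$ meets at most $m$ of these intervals, where $m$ may depend on all the data except $\eps$.
\end{enumerate}
\end{theorem}

Let $\cX$ be the closure of the set of admissible pairs in $\mathcal B\times\R^3$. It is a complete metric space containing $\{0\}\times\R^3$.

\begin{theorem}[Cantor spectrum]\label{th:main}
For all $(P_1,P_2)$ in a dense $G_\delta$ subset of $\cX\times\cX$, both frequency vectors are rationally independent and $\Sigma(P_1)+\Sigma(P_2)$ is nowhere dense.
\end{theorem}

By separation of variables, $\sigma(H)=\Sigma(P_1)+\Sigma(P_2)$. This set is unbounded and has no isolated points. Thus Theorem \ref{th:main} implies Theorem \ref{th:intro}.

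\begin{remark}[Scope]
We do not treat $d\ge3$, analytic $F_j$, or trigonometric polynomials. Admissible pairs are analytic, but the strip in which $P'-P$ is small shrinks at each step. This is why we need $\varphi(t)=o(t)$.
\end{remark}

\section{The effective Dirac Hamiltonian}\label{sec:4}

The system \eqref{eq:Dirac} has period $2\pi/\eps$. We call $\zeta\in\R$ \emph{stable} if its Floquet multipliers have modulus one.

\begin{proposition}\label{prop:Dirac}
Let $c_1,\delta,\eps,\rho\in(0,1)$ and $0<\gamma\le c_1\rho\delta/4$. Let $a\in C^2([-2\delta,2\delta];\R)$ satisfy $a(0)=0$ and $c_1\le a'\le1/(c_1\delta)$.
\begin{enumerate}
\item[(i)] The stable $\zeta$ with $|\zeta|\le(1-\rho/2)\delta$ form a union of at most $C/\eps$ intervals of length at most $C\exp(-\gamma^2/(C\eps))$, where $C$ depends only on $c_1$.
\item[(ii)] An interval of length $2\eps$ meets at most $m$ of them, where $m$ depends only on $c_1,\delta,\rho,\gamma$ and a bound for $a''$.
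\end{enumerate}
\end{proposition}

\begin{proof}
Below, $a$ and $a'$ are evaluated at $\zeta-\delta\cos\eps x$. Solutions of the form $r(e^{i\phi},e^{-i\phi})^T$ satisfy
\begin{equation}\label{eq:Prufer}
\phi'=a-\gamma\sin2\phi,\qquad (\log r)'=\gamma\cos2\phi .
\end{equation}
Let $\rot(\zeta)$ be the mean increment of $\phi$ per period. It differs by at most $\pi$ from the increment of any solution over any one period. Since $a'>0$, the usual Floquet theory applies. The function $\rot$ is continuous and nondecreasing, increases by $\pi$ on each band of stability, and is constant between bands.

\medskip
\noindent{\bf Step 1. Proof of (i).} As $|a|\le2/c_1$, we have $|\rot|\le C/\eps$. This bounds the number of bands. As in \cite{A09}, their lengths are controlled by the growth of transfer matrices.

In the interior of a band there is a Floquet solution $y$ with $y^*\sigma_3y=1$. Integrating $(y^*\sigma_3\partial_\zeta y)'=ia'|y|^2$ over a period gives
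\begin{equation}\label{eq:rot}
\rot'(\zeta)=\int_0^{2\pi/\eps}a'|y|^2\,dx\ge C^{-1}\max|y|^2 .
\end{equation}
The inequality holds because $|y|$ is periodic and $|y'|\le C|y|$. The fundamental matrix $(y,\sigma_1\bar y)$ has determinant one. Hence every transfer matrix has norm at most $2\max|y|^2$.

Since $|\zeta|<\delta$, the coefficient $a$ vanishes at some point. So $|a|\le\gamma/2$ on an interval of length $c_1\gamma/\eps$. By \eqref{eq:Prufer}, the cone $|\phi|\le\pi/12$ is forward invariant on this interval, and $(\log r)'\ge\gamma/2$ in the cone. Thus $2\max|y|^2\ge\exp(c_1\gamma^2/(2\eps))$, and \eqref{eq:rot} gives (i).

\medskip
\noindent{\bf Step 2. Proof of (ii).} Constants now depend on the same quantities as $m$. By (i), we may assume that $\eps$ is small. Put $\mathsf k:={\rm sgn}(a)\sqrt{(a^2-\gamma^2)_+}$. We claim the Bohr--Sommerfeld estimate
\begin{equation}\label{eq:BS}
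\rot(\zeta)=\int_0^{2\pi/\eps}\mathsf k\,dx+O(1).
\end{equation}
There are four turning points $a=\pm\gamma$ per period. They are uniformly simple in the variable $\eps x$, because $|\cos\eps x|\le1-\rho/4$ at each of them. So $\partial_\zeta\mathsf k$ has only inverse square root singularities, and the integral has Lipschitz constant $O(1/\eps)$ in $\zeta$. Therefore \eqref{eq:BS} implies (ii).

Write $u+iv=re^{i(\phi+\pi/4)}$, so that $u'=-(a-\gamma)v$ and $v'=(a+\gamma)u$. For any $\lambda>0$, the angle $\psi:=\arg(u+i\lambda v)$ differs from $\phi+\pi/4$ by less than $\pi/2$. Let $t$ be the distance to the nearest turning point. A period splits into a bounded number of intervals of three types.
\begin{itemize}
\item On $t\le\eps^{-1/3}$, take $\lambda=\eps^{\pm1/3}$ near $a=\pm\gamma$. Then $|\psi'|+|\mathsf k|=O(\eps^{1/3})$. Both sides of \eqref{eq:BS} receive $O(1)$.
\item Where $|a|<\gamma$, the angle crosses the two coordinate axes in opposite directions only. It changes by at most $\pi$, and $\mathsf k=0$.
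\item On the rest, take $\lambda=\sqrt{(a-\gamma)/(a+\gamma)}$. Then $\psi'=\mathsf k+b\sin2\psi$ with $b=\lambda'/(2\lambda)=O(1/t)$. Moreover, $|\mathsf k|\asymp\sqrt{\eps t}$ and $(b/\mathsf k)'=O(\eps^{-1/2}t^{-5/2})$. We write
\[
b\sin2\psi=\frac b{\mathsf k}\,\psi'\sin2\psi-\frac{b^2}{\mathsf k}\sin^22\psi
\]
and integrate the first term by parts. Since $\eps^{-1/2}t^{-3/2}\le1$, we get $\int b\sin2\psi\,dx=O(1)$.
\end{itemize}
This proves \eqref{eq:BS}.
\end{proof}

\section{From almost flat bands to spectral gaps}\label{sec:5}

In this section, we assume Theorem \ref{th:flat} and prove Theorem \ref{th:main}.

\subsection{Avoiding a finite set}

\begin{lemma}\label{lem:avoid}
Let $P$ be admissible, $I$ a bounded open interval, $\beta>0$ and $m\ge1$ an integer. The following holds for all sufficiently small $\eta>0$. If $\cA\subset[-m,m]$ has at most $m$ points in every interval of length $\eta$, then there are $E\in I$ and an admissible $P'$ with
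\[
\|P'-P\|<\beta,\qquad \dist\big(E-\cA,\Sigma(P')\big)>e^{-1/(m\eta)} .
\]
\end{lemma}

Any fixed finite set $\cA$ satisfies the hypothesis if $m$ is large.

\begin{proof}
Let $S,\delta_0$ be given by Theorem \ref{th:flat} with $\Lambda=\sup I+m+1$. Put $\delta=b\eta$, where $b\le1/(10m)$ is a small constant independent of $\eta$ and $\cA$. We have $\#\cA\le3m^2/\eta$. So the set of $E$ with $\dist(E-\cA,\partial S)<10\delta$ has measure at most $60bm^2\,\#\partial S$. For small $b$, we can pick $E_0$ outside this set and in the middle half of $I$.

Split $(E_0-\cA)\cap S$ into clusters, by joining consecutive points at distance at most $10\delta$. Since $10m\delta\le\eta$, each cluster has at most $m$ points.

Let $\rho=1/(10m)$ and consider the translates of the grid $2(1+5\rho)\delta\Z$. A given point is farther than $(1-2\rho)\delta$ from the grid for a proportion less than $7\rho$ of the translates. As $7\rho m<1$, each cluster admits a translate that comes within $(1-2\rho)\delta$ of all its points. Let $\Xi$ consist of the grid points used in this way, over all clusters. They lie in $S$ and are at distance at least $9\delta$ from $\partial S$. Points coming from different clusters are at least $8\delta$ apart. Thus Assumption \ref{ass} holds.

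Apply Theorem \ref{th:flat} with $s=b/(4m)$ and
\[
\gamma=C^{-1}e^{-1/(4m\eta)},\qquad \eps=\gamma^3 .
\]
Let $|E-E_0|\le\rho\delta/2$ and $x\in\cA$. If $E_0-x\notin S$, then $\dist(E-x,\Sigma(P'))\ge7\delta$ by (a). Otherwise $E-x$ stays in one window, at distance at least $\rho\delta/2$ from its ends. By (b), the set of those $E$ for which the conclusion fails has measure at most
\[
\frac{3m^2}\eta\cdot\frac C\eps\Big(Ce^{-1/(C\gamma)}+2e^{-1/(m\eta)}\Big)=O\big(\eta^{-1}e^{-1/(4m\eta)}\big).
\]
For small $\eta$ this is less than $\rho\delta$, so a suitable $E$ exists.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

For a bounded open interval $I$, let
\[
\mathcal G_I:=\{(P_1,P_2)\in\cX\times\cX;\ I\not\subset\Sigma(P_1)+\Sigma(P_2)\}.
\]
The spectra are locally uniformly bounded below, so $\mathcal G_I$ is open by Lemma \ref{lem:closed}. For $k\ne0$, the condition $k\cdot\omega\ne0$ is open and dense in $\cX$. By Baire's theorem, it suffices to show that each $\mathcal G_I$ is dense.

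Let $P_1,P_2$ be admissible and $0<\beta<1$. Fix $\Lambda>\sup I+\|F_1\|_{\mathcal B}+2$. If $\|P-P_1\|<1$ and $E\in I$, then $E-\Sigma(P)\subset(-\infty,\Lambda-1]$. Let $S,\delta_0$ be given by Theorem \ref{th:flat} for $P_2$, $\Lambda$ and $\beta$.

\medskip
\noindent{\bf Step 1. Gaps for the edges.} By Lemma \ref{lem:avoid} with $\cA=\partial S$, there are $E'\in I$ and an admissible $P_1'$ with $\|P_1'-P_1\|<\beta$ such that $E'-\partial S$ misses $\Sigma(P_1')$. Fix $\delta\le\delta_0$ so small that the edges are $3\delta$-separated and that $E'-\cN_0$ also misses $\Sigma(P_1')$, where
\[
\cN_0:=\partial S+[-6\delta,6\delta].
\]
By Lemma \ref{lem:closed}, this persists for all $(P,E)$ near $(P_1',E')$.

\medskip
\noindent{\bf Step 2. Gaps for the intervals between windows.} Let $\cA_0:=\delta(2\Z+1)\cap[\min S-1,\Lambda+1]$. Apply Lemma \ref{lem:avoid} to $\cA_0$ inside the neighbourhood found in Step 1, and use Lemma \ref{lem:closed} again. We obtain $r>0$, an open interval $I''\subset I$, an admissible $P_1''$, and a neighbourhood $\mathcal U$ of $P_1''$ inside the $\beta$-ball around $P_1$, such that
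\begin{equation}\label{eq:safe}
(E-\cN)\cap\Sigma(P)=\emptyset\quad\text{for all }P\in\mathcal U,\ E\in I'',\qquad \cN:=\cN_0\cup(\cA_0+[-r,r]).
\end{equation}

\medskip
\noindent{\bf Step 3. Flattening the second spectrum.} Let $\Xi$ be the set of points of $2(1+5\rho)\delta\Z$ that lie in $S\cap(-\infty,\Lambda]$ at distance at least $3\delta$ from $\partial S$. Assumption \ref{ass} holds.

Consider a point of $S+[-2\delta,2\delta]$ that is at most $\Lambda-1$ and is not in $\cN$. It belongs to $S$, is farther than $6\delta$ from $\partial S$, and is within $\delta-r$ of $2\delta\Z$. We can therefore fix $\rho$ so small that every such point lies in a window.

Fix $s=1$ and $\gamma$ as in \eqref{eq:range}. For each small $\eps$, Theorem \ref{th:flat} gives an admissible $P_2^\eps$ within $\beta$ of $P_2$. Let $\cA_\eps$ be the set of midpoints of the intervals in (b). By (a)--(c), there is $m$ independent of $\eps$ with the following properties for small $\eps$. The set $\cA_\eps$ satisfies the hypothesis of Lemma \ref{lem:avoid} with $\eta=\eps$, and
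\begin{equation}\label{eq:cover}
\Sigma(P_2^\eps)\cap(-\infty,\Lambda-1]\subset\cN\cup\big(\cA_\eps+[-e^{-1/(m\eps)},e^{-1/(m\eps)}]\big).
\end{equation}

\medskip
\noindent{\bf Step 4. Conclusion.} The data $P_1''$, $I''$, $\mathcal U$ and $m$ do not depend on $\eps$. For small $\eps$, Lemma \ref{lem:avoid} therefore gives an admissible $P\in\mathcal U$ and $E\in I''$ with
\[
\dist(E-\cA_\eps,\Sigma(P))>e^{-1/(m\eps)}.
\]
By \eqref{eq:safe} and \eqref{eq:cover}, $E\notin\Sigma(P)+\Sigma(P_2^\eps)$. Hence $(P,P_2^\eps)\in\mathcal G_I$. \qed

\section{Proof of Theorem \ref{th:flat}}\label{sec:6}

We give the construction in five steps. It uses two lemmas, which are proved in Subsections \ref{sec:glue} and \ref{sec:match}.

\medskip
\noindent{\bf Step 1. A slow phase and the choice of parameters.}

Choose $\omega^0\in\mathbb Q(\sqrt2)^3$ whose components span $\mathbb Q(\sqrt2)$ over $\mathbb Q$. We take it so close to the frequency of $P$ that $\|P_{\omega^0}-P\|<\beta/4$ in the family \eqref{eq:family}. Set $S:=S_{\omega^0}$. There is $\ell\in\Z^3\setminus\{0\}$ with $\ell\cdot\omega^0=0$. The slow phase is
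\[
X:=\ell\cdot\theta .
\]
Given $\eps$, pick a rationally independent $\omega'=\omega^0+O(\eps)$ with $\ell\cdot\omega'=\eps$. From now on $(F,\omega)$ denotes the admissible pair $P_{\omega'}$, so that $DX=\eps$. Its edges are within $O(\eps)$ of those of $S$.

Near an edge $e$, we have $p'(w)={\rm const}\cdot(w-e)^{-1/2}(1+O(w-e))$ with a nonzero constant. Inside the bands we take the branch with $p'>0$. We can therefore fix $c_0>0$ and $\delta_0\in(0,1)$, uniformly in small $\eps$, such that:
\begin{itemize}
\item $\delta_0\|\cos X\|_{\mathcal B}<\beta/4$;
\item within $4\delta_0$ of each edge, Lemma \ref{lem:frames}(iii) applies and the term $O(w-e)$ has modulus at most $1/10$;
\item $\re p'\ge c_0$ on every disc of radius at most $3\delta_0$ that is centred in the spectrum below $\Lambda+1$ and contains no edge.
\end{itemize}

Now let $\rho$ and $s$ be given. We write $C_\rho\ge1$ for constants depending only on $\rho$ and on the choices made so far. The module $\Z^3\cdot\omega^0$ contains a nonzero multiple of $\Z+\sqrt2\,\Z$, and $\sqrt2$ is badly approximable. Hence, for each $\xi\in\Xi$, there are $k\in\Z^3$ and $c\in\R$ with
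\begin{equation}\label{eq:label}
p(c)=k\cdot\omega/2,\qquad |c-\xi|\le\rho\delta/4,\qquad |k|\le C_\rho/\delta .
\end{equation}
The error $k\cdot(\omega-\omega^0)=O(\eps/\delta)$ is negligible here by \eqref{eq:range}. We call these points $c$ the \emph{inner centres}. By a \emph{centre} we mean an inner centre or an edge of the spectrum of $(F,\omega)$. Distinct centres are at least $(2+\frac{19}2\rho)\delta$ apart.

Let $A_0$ be a large absolute constant. Fix $h\in(0,h_0]$, independent of $\delta$, such that
\begin{equation}\label{eq:h}
h|k|\le\frac s{A_0\delta}\ \text{ for all $k$ in \eqref{eq:label}},\qquad h|\ell|\le\kappa' .
\end{equation}
The number $\kappa'>0$ is specified in Subsection \ref{sec:match} and does not depend on $h$. Put
\[
Q:=C_*\,e^{s/(A_0\delta)} .
\]
We take $C_*$ so large that, for all $\delta\le\delta_0$, the number $Q$ exceeds $1/\delta$ and every constant below that is independent of $\delta,\gamma,\eps,\Xi$. With $C\ge C_*^{A_0}$, condition \eqref{eq:range} gives $\gamma\le Q^{-A_0}$.

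We write $u\preceq v$ if $|u|\le Q^Av$ for an absolute constant $A$. Only finitely many such exponents occur, and none depends on $A_0$. So every quantity $\preceq\gamma$ below is smaller than any fixed power of $1/Q$, once $A_0$ is large.

\medskip
\noindent{\bf Step 2. Gluing local systems.}

Consider at most $Q$ closed discs $\Delta_c$ centred in $[-Q,Q]$, with radii in $[1/Q,1]$ and mutual distances at least $1/Q$. (We may assume $\delta_0\le1/2$, so that all discs used below qualify.) Let $\Gamma$ be the union of their boundaries. Let $1/Q\le h'\le h$. Let $f(\zeta)$ and $G(\theta,\zeta)$ be real and holomorphic for $\zeta$ near $\Gamma$, with $G$ holomorphic and $2\pi$-periodic in the strip of width $h'$. Suppose that
\begin{equation}\label{eq:small}
|\partial_\zeta^j(f-\zeta)|+|\partial_\zeta^j(G-I)|_{h'}\le\mu\quad\text{on }\Gamma,\qquad 0\le j\le3 .
\end{equation}
Denote by $\Delta_\out$ the closed exterior of $f(\Gamma)$. Below, $\bullet$ stands for $c$ or for ``out''.

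\begin{lemma}[Gluing]\label{lem:glue}
Let $L^\bullet(\theta,\zeta)$ be continuous in $\theta\in\T^3$ and holomorphic in $\zeta$ near $\Delta_\bullet$. Assume that
\[
G(\cdot,\zeta):L^c(\cdot,\zeta)\to L^\out(\cdot,f(\zeta))\ \text{ on }\partial\Delta_c,\qquad L^\out=L_{F_0}(\cdot,\zeta)+O(1/\zeta)\ \text{ at }\infty,
\]
with $F_0$ real-valued. There is an absolute $A$ such that, if $\mu\le Q^{-A}$, there are a real function $F_*$, and real $Z^\bullet,M^\bullet$ holomorphic in $\Delta_\bullet$ and continuous up to the boundary, with
\begin{gather}
M^\bullet:L^\bullet(\cdot,\zeta)\to L_{F_*}(\cdot,Z^\bullet(\zeta)),\label{eq:conj}\\
Z^c=Z^\out\circ f,\qquad M^c=(M^\out\circ f)\,G\qquad\text{on }\partial\Delta_c,\label{eq:jump}\\
|F_*-F_0|_{h'/2}+|Z^\bullet-\zeta|+|M^\bullet-I|_{h'}\preceq\mu .\label{eq:est}
\end{gather}
Moreover, $M^\out$ and $Z^\out-\zeta$ are holomorphic at infinity. Every real number equals $Z^\bullet(\zeta)$ for some $\bullet$ and some real $\zeta\in\Delta_\bullet$.
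\end{lemma}

\noindent{\bf Step 3. Opening a small gap at each inner centre.}

Let $c$ be an inner centre. On the disc $|w-c|<(2+9\rho)\delta$, take a normalized frame $\Phi_c$ with exponent $q=p-k\cdot\omega/2$, so that $q(c)=0$. By \eqref{eq:unique}, after multiplying its second column by a constant we have $\Phi_c^\sharp=\Phi_c\sigma_1$. By \eqref{eq:framebound}, \eqref{eq:h} and Harnack's inequality for $\re q'$, on the disc of radius $(2+8\rho)\delta$ we have
\begin{equation}\label{eq:q}
|\Phi_c^{\pm1}|_h\preceq1,\qquad C_\rho^{-1}q'(c)\le\re q'\le|q'|\le C_\rho q'(c),\qquad c_0\le q'(c)\le C_\rho/\delta .
\end{equation}
In particular, $q$ is univalent there. Set
\[
\Delta_c:=\{|w-c|\le\rho\delta/4\},\qquad L^c:=L_F+\gamma\,\Phi_c\sigma_1\Phi_c^{-1},\qquad L^\out:=L_F .
\]
Then $\Phi_c:iq\sigma_3+\gamma\sigma_1\to L^c$. For $\rho\delta/8\le|w-c|\le(2+7\rho)\delta$, define $T$ near $I$ and $f$ near the identity by
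\[
T:=e^{\tau\sigma_2},\qquad\tanh2\tau=-\gamma/q,\qquad q\circ f=q\sqrt{1-\gamma^2/q^2}.
\]
A direct computation gives $T^{-1}(iq\sigma_3+\gamma\sigma_1)T=i(q\circ f)\sigma_3$. Hence
\[
G:=(\Phi_c\circ f)\,T^{-1}\Phi_c^{-1}:\ L^c\to L^\out\circ f .
\]
The matrix $G$ is real because $\sigma_1T^\sharp\sigma_1=T$. Cauchy's estimates give \eqref{eq:small} with $h'=h$ and $\mu\preceq\gamma$.

Let $F_1,Z^\bullet,M^\bullet$ be given by Lemma \ref{lem:glue}; within this section $F_1$ denotes this intermediate potential. Then $|F_1-F|_{h/2}\preceq\gamma$. The formulas \eqref{eq:jump} continue $Z^c$ and $M^c$ to the disc of radius $(2+7\rho)\delta$, and \eqref{eq:conj} and \eqref{eq:est} remain valid there.

We now express the Bloch data of $F_1$ in the new energy variable $z=Z^\bullet(w)$.
\begin{itemize}
\item At distance at least $\rho\delta/2$ from all centres, each normalized frame $\Phi$ of $F$ gives a frame $\Phi_1:=(M^\out\Phi)\circ(Z^\out)^{-1}$ of $F_1$. Its exponent is $q_1:=q\circ(Z^\out)^{-1}$. By Lemma \ref{lem:frames}(ii), the matrix $W_1:=\partial_z\Phi_1\,\Phi_1^{-1}$ is single-valued, real and $O(1/z)$.
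\item Around each centre $c$, for $|z-c|\le(2+6\rho)\delta$, we have a holomorphic conjugacy $\mathsf B_c:\mathsf C_c(z)\to L_{F_1}(\cdot,z)$. For an inner centre it is
\[
\mathsf B_c:=(M^c\Phi_c)\circ(Z^c)^{-1},\qquad \mathsf C_c:=ia_c\sigma_3+\gamma\sigma_1,\qquad a_c:=q\circ(Z^c)^{-1}.
\]
For an edge it is $\mathsf B_c:=(M^\out B_c)\circ(Z^\out)^{-1}$, with $\mathsf C_c:=C_c\circ(Z^\out)^{-1}$.
\item For $\rho\delta/2\le|z-c|\le(2+6\rho)\delta$, we have locally
\begin{equation}\label{eq:BT}
\Phi_1=\mathsf B_c\mathsf T_c(z),\qquad \mathsf T_c^{-1}\mathsf T_c'\text{ is off-diagonal},\qquad |\Phi_1^{\pm1}|_{h/2}+|\mathsf T_c^{-1}\mathsf T_c'|\preceq1 .
\end{equation}
For an inner centre, take $\Phi=\Phi_c$ and $\mathsf T_c=T\circ(Z^c)^{-1}$, and use \eqref{eq:jump}. For an edge, take a normalized $\Phi$ whose exponent vanishes at $c$, and $\mathsf T_c=\Phi(0,\cdot)\circ(Z^\out)^{-1}$.
\end{itemize}
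On the last annulus, $q_1-q$ and its derivative are $\preceq\gamma$. By \eqref{eq:q}, or by the expansion at the edge, there is $q_*\succeq1$ such that
\begin{equation}\label{eq:qstar}
q_*\le|q_1|\le C_\rho q_* .
\end{equation}

\medskip
\noindent{\bf Step 4. The slow modulation.}

Substitute $z=\zeta-\delta\cos X$, so that $Dz=\eps\delta\sin X$. We define new systems
\[
L^\out(\theta,\zeta):=L_{F_1}(\theta,z)+(Dz)W_1(\theta,z),\qquad
L^c(\theta,\zeta):=L_{F_1}(\theta,z)+(Dz)(\partial_z\mathsf B_c\,\mathsf B_c^{-1})(\theta,z).
\]
For real $\theta$, the first is defined when $\zeta$ is farther than $(1+2\rho)\delta$ from all centres. The second is defined for $|\zeta-c|<(1+4\rho)\delta$. The terms containing $Dz$ make the effective descriptions exact:
\begin{equation}\label{eq:exact}
\Phi_1(\theta,z):\ iq_1(z)\sigma_3\to L^\out,\qquad \mathsf B_c(\theta,z):\ \mathsf C_c(z)\to L^c .
\end{equation}
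Also, $L^\out=L_{F_1+\delta\cos X}(\cdot,\zeta)+O(1/\zeta)$.

\begin{lemma}[Matching]\label{lem:match}
Around each centre $c$ there is a disc $\Delta_c$, of radius between $(1+\frac52\rho)\delta$ and $(1+\frac72\rho)\delta$, with the following property. There are $f$ and $G$ as in Step 2, with $h'=h/2$ and $\mu\preceq\eps$, such that $G:L^c\to L^\out\circ f$ on $\partial\Delta_c$.
\end{lemma}

We apply Lemma \ref{lem:glue} a second time. Call the resulting potential $F'$ and the energy maps $\widehat Z^\bullet$, and set $P':=(F',\omega)$. Then
\[
|F'-F-\delta\cos X|_{h/4}\preceq\gamma .
\]
By \eqref{eq:embed} and Step 1, $\|P'-P\|<\beta$.

\medskip
\noindent{\bf Step 5. Conclusion.}

Write a real energy as $E=\widehat Z^\bullet(\zeta)$ with $\zeta$ real; then $E-\zeta\preceq\eps$. By \eqref{eq:conj} and \eqref{eq:exact}, the equation $H_{P',0}\psi=E\psi$ is conjugate, by a bounded matrix with bounded inverse, to one of the periodic traceless systems
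\[
y'=iq_1(\zeta-\delta\cos\eps x)\sigma_3\,y\qquad\text{or}\qquad y'=\mathsf C_c(\zeta-\delta\cos\eps x)\,y .
\]
The same holds for the other phases, up to a translation in $x$. If the multipliers have modulus one, there is a bounded solution, so $E\in\Sigma(P')$ and the Lyapunov exponent is zero. Otherwise there is an exponential dichotomy, so $E\notin\Sigma(P')$.

In the first system, $(Z^\out)^{-1}(\zeta-\delta\cos\eps x)$ stays in one band or in one gap of $(F,\omega)$. The multipliers have modulus one exactly in the case of a band. This alternative is constant on each of the finitely many components of $\Delta_\out\cap\R$. In the second system, the trace of the monodromy is real-analytic on the compact interval $\Delta_c\cap\R$.

Hence $\Sigma(P')$ has finitely many components and contains a half-line. As it has no isolated points, $P'$ is admissible. The same description gives (a), because the discs have radius at most $1.35\delta$.

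Finally, let $\xi\in\Xi$, let $c$ be its inner centre, and let $c':=Z^c(c)$ be the zero of $a_c$. By \eqref{eq:label} and \eqref{eq:est}, $I_\xi$ lies in the image of $\{\zeta\in\R;\ |\zeta-c'|\le(1-\rho/2)\delta\}$ under $\widehat Z^c$. The derivative of $\widehat Z^c$ there is between $1/2$ and $2$. By \eqref{eq:q}, the function $a=a_c(c'+\cdot)$ satisfies the hypotheses of Proposition \ref{prop:Dirac}, with $c_1$ independent of $\delta,\gamma,\eps,\Xi$. Its second derivative is bounded independently of $\eps$. That proposition gives (b) and (c), after enlarging $C$. \qed

\subsection{Proof of Lemma \ref{lem:glue}}\label{sec:glue}

\noindent{\bf Step 1. The jump conditions.} For $u\in C^{1/2}(\Gamma)$, consider the Cauchy integrals
\[
\cC u(\zeta):=\frac1{2\pi i}\int_\Gamma\frac{u(t)\,dt}{t-\zeta},\qquad \widetilde\cC u(\zeta):=\frac1{2\pi i}\int_\Gamma\frac{u(t)f'(t)\,dt}{f(t)-\zeta},
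\]
with counterclockwise orientation. Let $\cC_+u$ be the boundary value of $\cC u$ from inside the discs. Let $\widetilde\cC_-u$ be the boundary value of $\widetilde\cC u$ from $\Delta_\out$, composed with $f$.

By the Plemelj--Privalov theorem, $\|\cC_+\|\preceq1$ on $C^{1/2}(\Gamma)$, and $\cC_+-\widetilde\cC_-=1+\cK$. The operator $\cK$ has kernel
\[
-\frac1{2\pi i}\,\partial_t\log\frac{f(t)-f(\zeta)}{t-\zeta}.
\]
By \eqref{eq:small}, this kernel is $\preceq\mu$ in $C^1(\Gamma\times\Gamma)$. So Neumann series solve the scalar and matrix equations
\[
(1+\cK)u=f-\zeta,\qquad (1+\cK)U=(I+\widetilde\cC_-U)(G-I).
\]
The solutions are real, have norm $\preceq\mu$, and depend holomorphically on $\theta$. Set
\[
Z^c:=\zeta+\cC u,\qquad Z^\out:=\zeta+\widetilde\cC u,\qquad M^c:=I+\cC U,\qquad M^\out:=I+\widetilde\cC U .
\]
These functions satisfy \eqref{eq:jump}. Their bounds in \eqref{eq:est} follow from the maximum principle.

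\medskip
\noindent{\bf Step 2. The new energy plane.} Attach the discs to $\Delta_\out\cup\{\infty\}$ by the map $f$, which is conformal near $\Gamma$. This gives a compact connected Riemann surface. By \eqref{eq:jump}, the $Z^\bullet$ define a meromorphic function $Z$ on it with a single simple pole. Thus $Z$ is a biholomorphism onto the Riemann sphere. It commutes with complex conjugation, so real values are taken exactly at real points.

\medskip
\noindent{\bf Step 3. The new potential.} Define $\widetilde L:=(DM^\bullet+M^\bullet L^\bullet)(M^\bullet)^{-1}$. By \eqref{eq:jump} and the hypothesis on $G$, the two definitions agree along $\Gamma$. So $\widetilde L$ is an entire function of $Z$.

At infinity, $Z=\zeta+O(1/\zeta)$ and $M^\out=I+\mathsf m(\theta)/\zeta+O(\zeta^{-2})$, where $\mathsf m$ is real and $|\mathsf m|_{h'}\preceq\mu$. Expanding $\widetilde L$ there and using Liouville's theorem, we find
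\[
\widetilde L=\begin{pmatrix}-\mathsf m_{12}&1\\F_0+\mathsf m_{11}-\mathsf m_{22}-Z&\mathsf m_{12}\end{pmatrix}.
\]
Finally,
\[
\begin{pmatrix}1&0\\-\mathsf m_{12}&1\end{pmatrix}:\ \widetilde L\to L_{F_*}(\cdot,Z),\qquad F_*:=F_0+\mathsf m_{11}-\mathsf m_{22}+\mathsf m_{12}^2-D\mathsf m_{12}.
\]
We multiply each $M^\bullet$ on the left by this triangular matrix. Cauchy's estimate for $D\mathsf m_{12}$ completes \eqref{eq:est}. \qed

\subsection{Proof of Lemma \ref{lem:match}}\label{sec:match}

Fix a centre $c$, and define $\kappa>0$ by $\cosh\kappa=1+\rho$. We work on the set
\[
(1+2\rho)\delta\le|\zeta-c|\le(1+4\rho)\delta,\qquad |\im X|\le\kappa .
\]
There $\rho\delta\le|z-c|\le(2+5\rho)\delta$. For $\zeta$ in a disc of radius $\rho\delta/4$, the point $z$ stays in a disc not containing $c$. So one frame \eqref{eq:BT} serves for all $X$. Write
\[
q_\zeta(X):=q_1(\zeta-\delta\cos X),\qquad \bar q(\zeta):=\langle q_\zeta\rangle .
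\]
By \eqref{eq:exact}, in the frame $\Phi_1$ the outer system is $\eps\partial_Xy=iq_\zeta\sigma_3y$. The inner system is
\begin{equation}\label{eq:inner}
\eps\partial_Xy=(iq_\zeta\sigma_3+N)y,\qquad N:=-\eps\delta\sin X\;\mathsf T_c^{-1}\mathsf T_c'=\begin{pmatrix}0&n_1\\n_2&0\end{pmatrix}\preceq\eps .
\end{equation}

\medskip
\noindent{\bf Step 1. A non-resonant circle.} We have $|\bar q'|\preceq1$, and also $|\bar q'|\succeq1$. For an inner centre, the lower bound follows from \eqref{eq:q}. For an edge, $\arg(z-c)$ varies by less than $\pi$ as $X$ runs over $\T$. So $\arg q_1'$ varies by less than $2\pi/3$, and the lower bound follows as well.

The number $|\im q_1(z)|$ is the Lyapunov exponent of $F_1$. Hence $|\im q_1(z)|\succeq|\im z|$, by the Combes--Thomas estimate \cite{CT}. For real $X$ we have $\im z=\im\zeta$. Therefore $\im q_\zeta$ does not change sign on $\T$, and $|\im\bar q(\zeta)|\succeq|\im\zeta|$. For real $\zeta$, the statement about the sign holds by continuity.

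Suppose that $\dist(2\bar q,\eps\Z)<2\eps^{3/2}$ somewhere on a circle around $c$. Then $\dist(2\bar q,\eps\Z)\preceq\eps^{3/2}$ at one of the two real points of this circle. On each real segment of the annulus, $\bar q$ is real or purely imaginary, and $1\preceq|\bar q'|\preceq1$. So the radii of such circles form a set of measure $\preceq\eps^{1/2}$, which is less than $\rho\delta$. We can therefore choose $\Delta_c$ so that
\begin{equation}\label{eq:nonres}
\dist(2\bar q(\zeta),\eps\Z)\ge\eps^{3/2}\qquad\text{whenever }\dist(\zeta,\partial\Delta_c)\le\eps^2 .
\end{equation}
For these $\zeta$, the operators $\eps\partial_X\pm2iq_\zeta$ have inverses of norm $O(\eps^{-3/2})$ on $C(\T)$. To see this, apply variation of constants in the direction in which the homogeneous solution does not grow. By \eqref{eq:nonres}, its multiplier is at distance at least ${\rm const}\cdot\eps^{1/2}$ from $1$.

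\medskip
\noindent{\bf Step 2. Invariant lines.} The line spanned by $(1,u)^T$ is invariant under \eqref{eq:inner} if and only if
\begin{equation}\label{eq:Riccati}
\eps u'=n_2-2iq_\zeta u-n_1u^2 .
\end{equation}
Following Neishtadt \cite{Nei}, set $u_0:=0$ and
\[
u_{j+1}:=\frac{n_2-n_1u_j^2-\eps u_j'}{2iq_\zeta}.
\]
At each step we reduce the width of the strip by $2\eps/q_*$. By Cauchy's estimate, $\eps\partial_X$ then costs a factor at most $q_*/2$. By \eqref{eq:qstar} and induction, $u_j\preceq\eps$ uniformly in $j$, and $\sup|u_{j+1}-u_j|$ is at least halved at each step.

Let $J:=\lfloor\kappa q_*/(4\eps)\rfloor$, so that $J\ge\eps^{-1/2}$. Then $u_J$ solves \eqref{eq:Riccati} up to an error $\mathcal E$ with $|\mathcal E|\le2^{-J}$ on $|\im X|\le\kappa/2$. It is holomorphic in $\zeta$ on discs of radius $\rho\delta/4$, so its first three $\zeta$-derivatives are also $\preceq\eps$.

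Write $u=u_J+r$. Then \eqref{eq:Riccati} becomes
\[
(\eps\partial_X+2iq_\zeta)r=\mathcal E-2n_1u_Jr-n_1r^2 .
\]
Let $\zeta$ be as in \eqref{eq:nonres}. Since $n_1u_J\preceq\eps^2$, the contraction principle gives a solution $r=O(\eps^{-3/2}2^{-J})$ on $\T$, holomorphic in $\zeta$.

We continue $r$ into the strip by the differential equation. As long as $|r|\le1$, we have $\eps|r'|\le3C_\rho q_*|r|+2^{-J}$, with $C_\rho$ from \eqref{eq:qstar}. Gronwall's inequality along vertical segments gives
\[
|r|\le2^{-J/2}\qquad\text{for }|\im X|\le\kappa':=\frac\kappa{100\,C_\rho}.
\]
Each $\zeta$-derivative of $r$ costs only a factor $O(\eps^{-2})$. Hence $u$ and its first three $\zeta$-derivatives are $\preceq\eps$ near $\partial\Delta_c$. In the same way we obtain a periodic invariant line spanned by $(v,1)^T$, with the same bounds.

\medskip
\noindent{\bf Step 3. Definition of $f$ and $G$.} The matrix $Y_0:=\left(\begin{smallmatrix}1&v\\u&1\end{smallmatrix}\right)$ transforms \eqref{eq:inner} into the system with matrix
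\[
\diag(iq_\zeta+n_1u,\ -iq_\zeta+n_2v).
\]
Taking traces gives $n_1u+n_2v=-\eps(\log\det Y_0)'$. Thus $\langle n_1u+n_2v\rangle=0$.

Since $|\bar q'|\succeq1$, the equation
\[
\bar q(f(\zeta))=\bar q(\zeta)-i\langle n_1u\rangle
\]
has a unique solution with $f-\zeta\preceq\eps^2$. Define $d_1,d_2$ by $d_1(0)=d_2(0)=1$ and
\[
\eps d_1'/d_1=i(q_\zeta-q_{f(\zeta)})+n_1u,\qquad \eps d_2'/d_2=-i(q_\zeta-q_{f(\zeta)})+n_2v .
\]
The right-hand sides have mean zero and are $\preceq\eps^2$. So $d_1,d_2$ are periodic and $d_j-1\preceq\eps$. The matrix $Y:=Y_0\diag(d_1,d_2)$ maps solutions of the outer system at $f(\zeta)$ to solutions of \eqref{eq:inner}. Therefore
\[
G(\theta,\zeta):=\Phi_1\big(\theta,f(\zeta)-\delta\cos X\big)\,Y(X,\zeta)^{-1}\,\Phi_1\big(\theta,\zeta-\delta\cos X\big)^{-1}
\]
satisfies $G:L^c\to L^\out\circ f$. It is $2\pi$-periodic in $\theta$. The bounds on $f-\zeta$ and $Y-I$ also hold for three $\zeta$-derivatives. By \eqref{eq:h} and \eqref{eq:BT}, we obtain \eqref{eq:small} with $h'=h/2$ and $\mu\preceq\eps$.

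It remains to check that $f$ and $G$ are single-valued along the circle and real. By \eqref{eq:nonres}, the multipliers of \eqref{eq:inner} are distinct. So the columns of $Y$ span its two Floquet lines, and $Y$ is determined by $f$ and the conditions $Y_{11}(0)=Y_{22}(0)=1$. The value $f(\zeta)$ is in turn determined by these multipliers and by $f-\zeta\preceq\eps^2$.

In \eqref{eq:BT}, the columns of $\mathsf T_c$ are eigenvectors of $\mathsf C_c$, and $\mathsf T_c^{-1}\mathsf T_c'$ is off-diagonal. So two frames of this form differ by a constant diagonal or antidiagonal right factor $R$. Changing the frame replaces $Y$ by $R^{-1}YR$, and leaves $f$ and $G$ unchanged. This proves that they are single-valued.

Finally, $\mathsf B_c^\sharp$ equals $\mathsf B_c$ or $\mathsf B_c\sigma_1$. Hence $L^c$ is real, and $\Phi_1^\sharp$ is again of the form \eqref{eq:BT}. The same invariance gives $f^\sharp=f$ and $G^\sharp=G$. \qed

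\appendix
\section{Stability of spectral gaps}

\begin{lemma}\label{lem:closed}
The set $\{(P,E);\ E\in\Sigma(P)\}$ is closed in $\mathcal B\times\R^3\times\R$.
\end{lemma}

\begin{proof}
Let $E_n\in\Sigma(P_n)$ and $(P_n,E_n)\to(P,E)$. Fix $R\ge1$. Take a partition $\sum_j\chi_j^2=1$ with bounded overlap, where each $\chi_j$ is supported in an interval of length $R$ and $|\chi_j'|+|\chi_j''|\le C/R$. For $\|\psi\|=1$,
\[
\sum_j\|(H_{P_n,\theta}-E_n)\chi_j\psi\|^2\le C\|(H_{P_n,\theta}-E_n)\psi\|^2+CR^{-2},
\]
with $C$ independent of $n$, $\theta$ and $R$. After a translation, we find $\theta_n$ and a normalized $\psi_n$ supported in $[0,R]$ with $\|(H_{P_n,\theta_n}-E_n)\psi_n\|\le C/R$.

The potentials of $H_{P_n,\theta_n}$ and $H_{P,\theta_n}$ differ by $o(1)$, uniformly on $[0,R]$. Hence $\dist(E,\Sigma(P))\le C/R$ for every $R$.
\end{proof}

\end{document}
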